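\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Local smoothing over fractal time sets]{Local smoothing over fractal time sets in all dimensions and the harmonic mean of two Assouad dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
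We study $L^p$ local smoothing for half-wave propagators on $\R^d$ with times in a set of quasi-Assouad dimension $\gamma$ and Assouad dimension $\alpha$. When $\gamma/\alpha\le\max\{\frac13,\frac1{d-1}\}$, we find the optimal regularity exponent for the class of elliptic propagators, up to the endpoint, for every $2\le p<\infty$. The critical Lebesgue exponent is $2+\frac{2\mathfrak h}{d-1}$, where $\mathfrak h$ is the harmonic mean of $\gamma$ and $\alpha$. With no condition on $\gamma/\alpha$, we prove the diagonal form of a conjecture of Lee--Roncal--Zhang--Zhao for $d\ge3$ and $p\ge2+\frac{8\alpha}{3(d-1)}$. The proofs use entropy, a commutator argument, and a Kneser inequality for subspaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. We call $\psi$ an \emph{elliptic symbol} if it is real, smooth and homogeneous of degree one on an open cone in $\R^d\setminus\{0\}$, and its Hessian has $d-1$ positive eigenvalues. The main example is $\psi(\xi)=|\xi|$. Fix a nonzero smooth function $\varphi$ with compact support in that cone, and set
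\[
P_j=\varphi(2^{-j}D),\qquad s_p=(d-1)\Big(\frac12-\frac1p\Big).
\]
For fixed $t\in[1,2]$ and $2\le p\le\infty$, the $L^p$ norm of $e^{it\psi(D)}P_j$ is comparable to $2^{js_p}$ \cite{Mi,Pe,SSS}. Given a nonempty set $E\subset[1,2]$, we ask for which $s$ the estimate
\begin{equation}\label{ls}
\Big(\sum_{t\in E_j}\|e^{it\psi(D)}P_jf\|_p^p\Big)^{1/p}\le C2^{js}\|f\|_p
\end{equation}
holds for all $j\ge1$ and all $2^{-j}$-separated sets $E_j\subset E$. Necessarily $s\ge s_p$.

For $E=[1,2]$ and $\psi=|\xi|$, Sogge \cite{So} conjectured that every $s>s_p$ works when $p\ge2+\frac2{d-1}$. Guth--Wang--Zhang \cite{GWZ} proved this for $d=2$, and Gan--He--Li--Wu \cite{GHLW} reached $p\ge2+\frac8{3(d-1)}$, and slightly more for even $d$. A proof in all dimensions has recently been given by OpenAI (see \cite{Wa}). We do not use these results.

For thin sets the range of $p$ should be larger. Let $\mathcal N(E,\delta)$ be the number of intervals of length $\delta$ needed to cover $E$, and consider the bound
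\begin{equation}\label{cover}
\mathcal N(E\cap I,\delta)\le C\delta^{-\epsilon}(|I|/\delta)^a,\qquad \delta\le|I|\le1,
\end{equation}
for intervals $I$. The Assouad dimension $\dim_AE$ is the infimum of the $a$ for which \eqref{cover} holds with $\epsilon=0$. The quasi-Assouad dimension $\dim_{qA}E$ \cite{LX} is the infimum of the $a$ for which it holds for every $\epsilon>0$, with $C=C_\epsilon$. Lee--Roncal--Zhang--Zhao \cite{LRZZ} conjectured sharp $L^p$--$L^q$ estimates for sets of bounded Assouad characteristic. Up to an $\epsilon$-loss, their conjecture has the following diagonal form.

\begin{conj}\label{conj}
Let $\psi=|\xi|$ and $\dim_AE\le\alpha$. Then \eqref{ls} holds for all $s>s_p$ when $p\ge2+\frac{2\alpha}{d-1}$.
\end{conj}

Wheeler \cite{Wh} made a related conjecture. Beltran--Roos--Rutar--Seeger \cite{BRRS} proposed the version with $\dim_{qA}E$ in place of $\dim_AE$, and proved it for radial $f$. For general $f$, the sharp estimates in \cite{BRRS,LRZZ,Wh} lie off the diagonal. See also \cite{Sc} for weighted decoupling motivated by the problem. We know of no earlier result giving \eqref{ls} for all $s>s_p$ at some $p<2+\frac2{d-1}$, for sets of positive dimension.

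\subsection*{The sharp regularity exponent}
Our main result involves both dimensions.

\begin{thm}\label{main}
Let $d\ge2$, $0<\gamma\le1$ and $\alpha>0$, and assume that
\[
\gamma/\alpha\le\max\{\tfrac13,\tfrac1{d-1}\}.
\]
Let $\psi$ be an elliptic symbol, and let $E\subset[1,2]$ satisfy $\dim_{qA}E\le\gamma$ and $\dim_AE\le\alpha$. Then \eqref{ls} holds for $2\le p<\infty$ and
\begin{equation}\label{sharp}
s>\max\Big\{s_p,\ \frac\gamma p+\frac12\Big(1-\frac\gamma\alpha\Big)s_p\Big\}.
\end{equation}
In particular, it holds for all $s>s_p$ when
\[
p\ge p_*:=2+\frac{4\alpha\gamma}{(\alpha+\gamma)(d-1)}.
\]
If $\alpha\le1$, there are such $\psi$ and $E$ for which the right side of \eqref{sharp} cannot be lowered for any $p$.
\end{thm}

The condition on $\gamma/\alpha$ excludes no set when $d=2$. Taking $\alpha=1$, we get the sharp threshold $2+\frac{4\gamma}{(1+\gamma)(d-1)}$ in terms of the quasi-Assouad dimension alone. This holds for all $\gamma$ if $d=2$, for $\gamma\le\frac12$ if $d=3$, and for $\gamma\le\frac13$ if $d\ge4$. Taking $\alpha$ large is also allowed. In particular, any set with $\dim_AE\le 3\gamma$ and $\dim_{qA}E\le\gamma$ is covered for $p\ge2+\frac{3\gamma}{d-1}$.

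\subsection*{Sets of given Assouad dimension}
When $d\ge3$ and $\gamma/\alpha$ is close to one, a variant of the argument gives more.

\begin{thm}\label{second}
Let $d\ge3$ and $0<\gamma\le\alpha\le1$. Let $\psi$ be an elliptic symbol, and let $\dim_{qA}E\le\gamma$ and $\dim_AE\le\alpha$. Then \eqref{ls} holds for all $s>s_p$ when
\[
2+\frac{8\alpha\gamma}{(2\alpha+\gamma)(d-1)}\le p<\infty .
\]
In particular, Conjecture \ref{conj} holds for $p\ge2+\frac{8\alpha}{3(d-1)}$.
\end{thm}

For $\alpha=1$ this is the exponent of \cite{GHLW} in odd dimensions. For $\alpha<\frac34$ it lies below the range given by Sogge's conjecture. Two questions are left open. We do not prove Conjecture \ref{conj} in its full range for $d\ge3$. Also, the example in Theorem \ref{main} uses the symbol $|\xi'|^2/\xi_d$. The estimates hold for $\psi=|\xi|$, but we do not claim that $p_*$ is optimal for this particular symbol when $\gamma<\alpha$.

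\subsection*{The method}
From a nearly extremal wave we build a random light ray with a marked point, and we record its entropy at four independent scales. Such functions of several scales appear in the incidence work of Cohen--Pohoata--Zakharov \cite{CPZ}. The cells that detect $\|f\|_p$ are the wave envelopes of \cite{GWZ}.

Changes of time and of direction do not commute. If the time branches at scale $2^{-i}$ and the direction branches at scale $2^{-j}$, then the position is equidistributed along a subspace at scale $2^{-i-j}$. The proof adapts the high entropy argument of Einsiedler--Katok \cite{EK}, and the conclusion resembles Hochman's inverse theorem \cite{H}. A version of Kneser's inequality \cite{K} counts the scales $i+j$. Interference is controlled by an uncertainty principle applied one scale at a time, in the spirit of \cite{DJ}.

The distinction between the two dimensions is known in projection theory; compare \cite{CSWZ,O,OS} with \cite{OR}. Our example combines the digit construction of Orponen--Ren \cite{OR} with the Talbot effect.

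\subsubsection*{Organization}
In Section \ref{sec:ent} we deduce the estimates in Theorems \ref{main} and \ref{second} from two propositions. These are proved in Sections \ref{sec:geo} and \ref{sec:wave}. Section \ref{sec:sharp} contains the example.

Logarithms are to base $2$. We write $\HH$ for Shannon entropy and $\II$ for mutual information. \emph{Gibbs' inequality} is the bound $\E\log w(T)+\HH(T)\le\log\sum_Tw(T)$ for weights $w\ge0$.

\section{The entropy function of a wave}\label{sec:ent}

Put $n=d-1$, $\kappa=\frac p2-1$ and $\rho=\gamma/\alpha$, and write $N$ in place of $j$. After a finite partition and a linear change of variables, we have $x=(y,z)\in\R^n\times\R$ and $\psi(\zeta\omega,\zeta)=\zeta\phi(\omega)$. Here $\nabla^2\phi>0$ on $[-2,3]^n$, and $\varphi(\zeta\omega,\zeta)$ is supported where $\zeta\sim1$ and $\omega\in(0,1)^n$. Let $\mathbf s$ be the infimum of the exponents for which
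\begin{equation}\label{local}
\sum_{t\in E_N}\|e^{it\psi(D)}P_Nf\|^p_{L^p([0,1)^d)}\lesssim2^{\mathbf sN}\|f\|_p^p .
\end{equation}
The kernel decays rapidly outside a fixed ball, so \eqref{ls} holds for $s>\mathbf s/p$. It suffices to show that $\mathbf s\le n\kappa=ps_p$ at the critical $p$ of each theorem. The other $p$ follow by interpolation with the fixed time $L^\infty$ bound, or with the $L^2$ bound, which holds for $s>\gamma/2$. We may assume $\mathbf s>0$.

A \emph{configuration} is a sequence, indexed by infinitely many $N$, of finitely valued random triples $(t,x,\omega)\in E\times[0,1)^d\times[0,1)^n$. A subscript $a$ denotes rounding down to a multiple of $2^{-\lfloor aN\rfloor}$. Set
\[
Y^a=y+t\nabla\phi(\omega_a),\qquad Z^a=z+y\cdot\omega_a+t\phi(\omega_a).
\]
We call $P=(a,b,c,k)\in[0,\frac12]\times[0,1]^3$ \emph{admissible} if $c\le a+b$ and $b\le a+k$. Its \emph{cell} is the random variable
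\[
[P]=\big(\omega_a,\,(Y^a)_b,\,(Z^a)_c,\,t_k\big).
\]
Let $\PP([P])$ be the probability of the observed value of $[P]$. The configuration is \emph{uniform} if there is a function $H$ such that
\[
\sup_P\big|N^{-1}\log\PP([P])+H(P)\big|\to0\quad\text{in probability}.
\]
In that case $\HH([P])=NH(P)+o(N)$.

For $a\le a'$ we have
\begin{equation}\label{gauge}
Y^{a'}=Y^a+t\,O(2^{-aN}),\qquad Z^{a'}=Z^a+Y^a\cdot(\omega_{a'}-\omega_a)+t\,O(2^{-2aN}),
\end{equation}
where the coefficients of $t$ depend only on $\omega_{a'}$. We say that one variable \emph{determines} another if it does so up to boundedly many possibilities. By \eqref{gauge}, for admissible points, $[P']$ determines $[P]$ if $P\le P'$, and $([P],[P'])$ always determines $[P\vee P']$. Hence $H$ is increasing and Lipschitz, and
\begin{equation}\label{submod}
H(P\vee P')+H(P\wedge P')\le H(P)+H(P')
\end{equation}
when $P\wedge P'$ is admissible. By counting and \eqref{cover}, the four partial derivatives of $H$ are at most $n,n,1,\gamma$.

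On the triangle $\Delta=\{0\le a\le b,\ a+b\le1\}$ we put
\[
P(a,b)=(a,b,a+b,b-a),\qquad h(a,b)=H(P(a,b))-nb-(a+b).
\]
We call $k=b-a$ the \emph{depth} and the side $a+b=1$ the \emph{edge}. Rows are the lines on which $b$ is constant, and columns are those on which $a$ is constant. The subscript $\partial$ denotes restriction to the edge, as a function of $k\in[0,1]$.

\begin{lem}\label{diff}
There are functions $u,v,w,\beta$ on $\Delta$ with the following properties.
\begin{itemize}
\item[(i)] For a.e.\ $(a,b)$, the function $H$ is differentiable at $P(a,b)$ relative to the admissible set, with gradient $(u,v,w,\beta)$. As $b$ increases, $u$ is nonincreasing and left continuous on a.e.\ column, and so is $\beta$ on a.e.\ line of constant depth.
\item[(ii)] Let $0<\varsigma\le1$. For a.e.\ point of the line $a+b=\varsigma$ the following holds as $\eta\to0$. Among admissible points within $O(\eta)$ of $P(a,b)$ that satisfy $2a+k\le\varsigma$, raising the first coordinate by $\eta'$ raises $H$ by $u\eta'+o(\eta)$. Raising the last one by $\eta'$ raises $H$ by $\beta\eta'+o(\eta)$.
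\item[(iii)] Let $\mathcal R=\{(a,b)\in\Delta:a>a_0,\ b>b_1,\ k>k_0\}$. Let $\tilde v(b)$ be the essential supremum of $v$ on the row $b$ of $\mathcal R$. Let $\beta_-(k)$ be the value of $\beta$ at the lower end of the segment of depth $k$ in $\mathcal R$. For a.e.\ $a_0$ and $b_1$, and every $k_0\ge0$,
\[
\int\big(\tilde v(b)-v(a_0,b)\big)_+\,db\le\int(\beta_--\beta_\partial)\,dk,
\]
where the integrals run over the rows and depths that meet $\mathcal R$.
\end{itemize}
\end{lem}

We define $v_\partial$ by $h_\partial'=\beta_\partial+\frac12(v_\partial-u_\partial-n)$. By (i), the corresponding identity holds on a.e.\ line parallel to the edge. Let
\[
\Phi_\varrho(\sigma)=\min\{1,\sigma+\varrho\}\quad\text{if }\sigma,\varrho>0,\qquad\Phi_\varrho(\sigma)=0\quad\text{otherwise}.
\]

\begin{prop}\label{geo}
Fix a uniform configuration and $0<\varsigma\le1$. There are random functions $1\ge\sigma_1(a)\ge\dots\ge\sigma_n(a)\ge0$, called slopes, for which the following hold almost surely for a.e.\ $a\in(0,\varsigma/2)$. We have $\sum_i\sigma_i\ge u(a,\varsigma-a)$, and for a.e.\ $b\in(a,\varsigma-a)$,
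\begin{itemize}
\item[(i)] $v\ge\sum_i\Phi_{\beta/\alpha}(\sigma_i)$;
\item[(ii)] $w=1$ if $\sigma_1>\frac12$ and $\beta>0$;
\item[(iii)] $w\ge\Phi_v(\sigma_1)$ if $n=1$.
\end{itemize}
\end{prop}

Letting rational $\varsigma$ decrease to $a+b$, we obtain
\begin{equation}\label{vu}
v\ge u\quad\text{and}\quad v\ge\min\{1,u+\beta/\alpha\}\qquad\text{a.e.\ on }\{u>0,\ \beta>0\}.
\end{equation}
From now on the slopes are those constructed for $\varsigma=1$. On the edge we set
\[
\fd=\E\sum_i\min\{\sigma_i,1-\Phi_{\beta_\partial/\alpha}(\sigma_i)\},\qquad
\fm(k)=\int_0^k\Big(\beta_\partial+\tfrac12\min\{0,v_\partial+\fd-n\}\Big).
\]
Finally, we define on $\Delta$
\[
\Xi(a,b)=(1+\kappa)\fm(k)-\kappa h(a,b)-n\kappa k,\qquad\Xi_0=\max_a\Xi(a,a).
\]

\begin{prop}\label{wave}
For every $\epsilon>0$ there is a uniform configuration such that
\[
\mathbf s\le n\kappa+\Xi(0,1)-\Xi_0+\epsilon .
\]
\end{prop}

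Thus we have to show that $\Xi_\partial(1)\le\Xi_0$. Put
\[
r=n-\beta/\kappa,\qquad\varrho=\beta/\alpha\le\rho,\qquad\ell_\varrho(\sigma)=\sigma+\min\{\sigma,1-\Phi_\varrho(\sigma)\}.
\]
We have $\fm'\le\beta_\partial$ and
\begin{equation}\label{mprime}
(1+\kappa)\fm'\le(1+\kappa)\beta_\partial+\tfrac\kappa2(v_\partial+\fd-n).
\end{equation}
Also $\partial_bh=v+w+\beta-n-1$ and $\partial_ah=u+w-\beta-1$. Therefore the derivative of $\Xi$ with respect to the depth satisfies, almost everywhere,
\begin{align}
\Xi'&\le\kappa\Big(\tfrac12\E\sum_i\ell_\varrho(\sigma_i)-r\Big)&&\text{on the edge},\label{edge}\\
\Xi'&\le\kappa(n+1-v-w-r)-(1+\kappa)(\beta-\beta_\partial)&&\text{on columns},\label{col}\\
\Xi'&\le\kappa(u-r)-(1+\kappa)(\beta-\beta_\partial)&&\text{on rows}.\label{row}
\end{align}
A parameter is called \emph{generic} if it avoids the null sets in the statements being used.

\subsection{Proof of the estimate in Theorem \ref{main}}
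Here $\kappa=\frac{2\gamma}{n(1+\rho)}$. If $n=1$ we may assume $\alpha\le1$, so $\kappa\le1$ in all cases. We have
\begin{equation}\label{r}
r=\frac n2(1-\rho)+n(\rho-\varrho)\frac{1+\rho}{2\rho}\ge\frac n2(1-\rho)+n(\rho-\varrho).
\end{equation}
Let $v_*=\frac{1+\rho}2$ if $n=1$, and $v_*=1$ if $n\ge2$. If $u>r$, then $u>0$ and $\beta>0$. So \eqref{vu} and \eqref{r} give
\begin{equation}\label{dich}
u>r\quad\Longrightarrow\quad v\ge v_*\qquad\text{a.e.}
\end{equation}

Suppose that $\Xi_\partial(1)>\Xi_0$, and consider the depths at which the Lipschitz function $\Xi_\partial$ first reaches a level in $(\Xi_0,\Xi_\partial(1))$. Null sets and critical points have null image. Hence we can choose a generic $k_1$ with
\begin{equation}\label{record}
\Xi_\partial(k_1)>\Xi_0,\qquad\Xi_\partial(k_1)>\Xi_\partial(k)\ \text{ for }k<k_1,\qquad\Xi_\partial'(k_1)>0 .
\end{equation}
Let $a_0=\frac{1-k_1}2$, and let $\varrho_1,r_1$ be the values of $\varrho,r$ at this point of the edge. By \eqref{edge} we can fix an outcome for which Proposition \ref{geo} holds at $a_0$ and
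\[
\sum_i\ell_{\varrho_1}(\sigma_i)>2r_1\ge n(1-\varrho_1).
\]
This forces $\varrho_1>0$, since otherwise $r_1=n$. It also forces $\sigma_1>1-\varrho_1$, since $\ell_{\varrho_1}\le1-\varrho_1$ on $[0,1-\varrho_1]$. We claim that
\begin{equation}\label{claim}
n+1-v-w\le r+2(v_*-v)_+\qquad\text{a.e.\ on the column }a=a_0 .
\end{equation}

Let $n=1$. If $v>0$, Proposition \ref{geo} (iii) gives $1-w\le(\rho-v)_+\le(v_*-v)_+$, while $1-v\le\frac{1-\rho}2+(v_*-v)_+$. If $v=0$, then $\beta=0$ by part (i), so $r=1$. In both cases \eqref{claim} holds.

Let $n\ge2$, so that $\rho\le\frac12$. If $\beta=0$, then $r=n$ and \eqref{claim} is clear. If $\beta>0$, then $w=1$ by part (ii). Since $\ell_\rho\ge\ell_{\varrho_1}-(\rho-\varrho_1)$, the nonnegative numbers $1-\ell_\rho(\sigma_i)$ have sum less than $n\rho$. Moreover,
\[
1-\Phi_\rho(\sigma)\le\frac{1-\rho}{2\rho}\big(1-\ell_\rho(\sigma)\big).
\]
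Indeed, both sides are piecewise affine for $\sigma>0$, and one checks the points $0^+$, $\frac{1-\rho}2$, $1-\rho$ and $1$. At $\sigma=0$ the inequality holds if $\rho\le\frac13$. If $\rho>\frac13$, then $n=2$ and $n\rho\le1$, so no $\sigma_i$ is zero. Summing, and using part (i) and \eqref{r}, we get
\[
n-v\le\sum_i\big(1-\Phi_\rho(\sigma_i)\big)+n(\rho-\varrho)\le r .
\]
This proves \eqref{claim}.

Let $\mathcal F$ be the set of $b\in(a_0,1-a_0)$ such that $u\le r$ a.e.\ on the part of the row $b$ where $a>a_0$. Let $R(b)$ be the right endpoint of this row in $\Delta$. By \eqref{dich}, $\tilde v(b)\ge v_*$ for a.e.\ $b\notin\mathcal F$. For generic $b_1\in\mathcal F$, integrate $\Xi'$ along the row from $R(b_1)$ to $(a_0,b_1)$, and then up the column to the edge. We use \eqref{col}, \eqref{row}, \eqref{claim} and Lemma \ref{diff} (iii). Since $2\kappa\le1+\kappa$, the result is
\begin{equation}\label{path}
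\Xi_\partial(k_1)\le\Xi(R(b_1))+2\kappa\int_{\mathcal F\cap(b_1,1-a_0)}\big(v_*-v(a_0,b)\big)_+\,db .
\end{equation}
If $\mathcal F$ is null, the column alone gives $\Xi_\partial(k_1)\le\Xi(a_0,a_0)$, against \eqref{record}. Otherwise let $b_1$ increase to $b_*=\operatorname{ess\,sup}\mathcal F$.

If $b_*<1-a_0$, we get $\Xi_\partial(k_1)\le\Xi(R(b_*))$. The point $R(b_*)$ has depth zero, or lies on the edge at a depth below $k_1$. This contradicts \eqref{record}.

If $b_*=1-a_0$, we use $v(a_0,a_0+k)\ge\Phi_{\beta_\partial(k)/\alpha}(\sigma_1)$. Since $k_1$ is a Lebesgue point of $\beta_\partial$, and $\varrho_1>0$ and $\sigma_1+\varrho_1>1$, the integral in \eqref{path} is $o(b_*-b_1)$. This contradicts $\Xi_\partial'(k_1)>0$.\qed

\subsection{Proof of Theorem \ref{second}}
Now $n\ge2$ and $\kappa=\frac{4\gamma}{n(2+\rho)}$, so $r\ge\frac n4(2-\varrho)$. Let $k_0$ be maximal such that $\beta_\partial=0$ a.e.\ on $[0,k_0]$. At depths below $k_0$, the right sides of \eqref{edge} and \eqref{row} are nonpositive. Hence $\Xi\le\Xi_0$ at all points of depth $k_0$.

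If $\varrho>0$ and $\sigma\le\frac12$, then $\ell_\varrho(\sigma)\le\max\{1-\varrho,\frac12\}\le1-\frac\varrho2$. So $\Xi_\partial'\le0$ wherever $\sigma_1\le\frac12$ almost surely. It is therefore enough to prove $\Xi_\partial(k_1)\le\Xi_0$ for a generic $k_1>k_0$ at which $\sigma_1>\frac12$ with positive probability. Let $a_0=\frac{1-k_1}2$ and $J=(k_0,k_1)$. On the column $a=a_0$ we have $w=1$ at a.e.\ depth where $\beta_\partial>0$.

Apply Lemma \ref{diff} (iii) with $b_1<a_0$. For generic $k'\in J$ with $\beta_\partial(k')>0$, \eqref{vu} gives $\tilde v(a+k')\ge u(a,1-a)$ for a.e.\ $a\in(a_0,\frac{1-k'}2)$. Letting $k'\downarrow k_0$, we see that the rows $b<\frac{1+k_0}2$ contribute at least $\frac12\int_Ju_\partial$ to $\int\tilde v$. The other rows contribute at least $\frac12\int_Jv_\partial$. To see this, integrate $v$ along $a+b=\varsigma$ and let $\varsigma\uparrow1$, using Lemma \ref{diff} (i). So, on the column,
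\[
\int_J(v+\beta-\beta_\partial)\,dk\ge\frac12\int_J(u_\partial+v_\partial)\,dk .
\]
We add the increments of $\Xi$ over $J$ along the edge and along the column. With \eqref{mprime}, this gives
\begin{align*}
2\Xi_\partial(k_1)-2\Xi_0&\le\int_J\Big(2(1+\kappa)\fm'-2\kappa\beta_\partial-\kappa v_\partial+\kappa\big(1-w-\tfrac n2\big)\Big)dk\\
&\le\kappa\int_J\Big(\fd+\frac n2+1-w-2r_\partial\Big)dk .
\end{align*}
Where $\beta_\partial>0$, we have $w=1$ and $\fd\le\frac n2(1-\varrho_\partial)$. Where $\beta_\partial=0$, we have $r_\partial=n$ and $\fd\le n$. As $n\ge2$, the integrand is nonpositive in both cases.\qed

\subsection{Proof of Lemma \ref{diff}}
For a.e.\ $a$, the derivative $\partial_aH(a,\mathbf r)$ exists for all rational $\mathbf r$ such that $(a,\mathbf r)$ is an interior admissible point. Let $u(a,b)$ be its infimum over those $\mathbf r$ that are strictly below $(b,a+b,b-a)$ in each coordinate. Define $\beta(a,b)$ in the same way from $\partial_kH(\mathbf r,b-a)$, with $\mathbf r<(a,b,a+b)$. Monotonicity and left continuity are immediate.

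The upper bound for the increment in (ii) follows from \eqref{submod}, by comparison with a fixed $\mathbf r$ that nearly attains the infimum. For the lower bound, note that an interior admissible point $(a',b',c',k')$ with $2a'+k'<\varsigma$ satisfies $(b',c',k')<(\varsigma-a',\varsigma,\varsigma-2a')$. So $\partial_aH\ge u(a',\varsigma-a')$ there, and we apply Lebesgue's differentiation theorem. The argument for $\beta$ is the same.

Letting rational $\varsigma$ decrease to $a+b$, we get the same expansions near a.e.\ $P(a,b)$, without the restriction on $2a+k$. Every nearby admissible point $(a',b',c',k')$ is joined to $P(c'-b',b')$ by admissible moves in the first and last coordinates. Rademacher's theorem for $H\circ P$ now gives (i).

For (iii), suppose first that $H$ is smooth. Its mixed second derivatives are nonpositive by \eqref{submod}. Along a row, and along a line of constant depth, we have respectively
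\[
\frac{dv}{da}=H_{ab}+H_{bc}-H_{bk}\le-H_{bk},\qquad\frac{d\beta}{da}=H_{ak}+H_{bk}+2H_{ck}\le H_{bk}.
\]
So the integral of $-H_{bk}$ over $\mathcal R$ lies between the two sides of (iii). In general, mollify $H$ at scale $\epsilon$ around $P+(0,0,-3\epsilon,3\epsilon)$ and work in $\mathcal R\cap\{a+b<\varsigma\}$, with $\varsigma<1$ generic. By (i), the gradients converge a.e.\ as $\epsilon\to0$. Apply Fatou's lemma and let $\varsigma\uparrow1$.\qed

\section{Sums of scales}\label{sec:geo}

In this section and the next, limits in $N$ are taken along a fixed nonprincipal ultrafilter. For samples and scales, ``almost every'' refers to the Loeb measure on the ultraproduct of the probability spaces involved. We use three standard facts \cite[Chapter 3]{AFHL}.
\begin{itemize}
\item Fubini's theorem holds for Loeb measures.
\item A measurable map into a separable metric space is a.e.\ the limit of maps on the original spaces. These form a \emph{lifting}.
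\item The \emph{diagonal principle} holds. Suppose that the limits in $N$ of countably many error terms tend to zero in measure as a parameter $\eta$ tends to $0$. Then the limits vanish a.e.\ if $\eta=\eta(N)\to0$ slowly enough.
\end{itemize}

\subsection{Tangent measures}
Let $L=L(N)\to\infty$. An interval in $[0,L]$ is \emph{long} if its length is not $o(L)$. Let $X$ be a bounded random vector and $\cC$ a random variable. We write $[X]_j$ for the dyadic cube of side $2^{-j}$ containing $X$, and $[X]=[X]_L$.

Take the law of $X$ given $\cC$, move the observed value of $X$ to the origin, dilate by $2^j$, and give the unit ball mass one. Let $\mu_j(X|\cC)$ be the vague limit, regarded up to a positive factor. For any law $\lambda$ of $X$, a covering argument gives
\begin{equation}\label{doubling}
\E\big[\lambda(B(X,R\delta))/\lambda(B(X,\delta))\big]\lesssim R^C,\qquad R\ge1 .
\end{equation}
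So $\mu_j$ is almost surely a Radon measure whose support contains $0$. Let $V_j(X|\cC)$ be the span of its support, and $\Gamma_j(X|\cC)$ the group of translations preserving it. Then $\Gamma_j\subset V_j=V_{j+1}$. The scale $j$ is chosen uniformly in $[0,L]$.

\begin{lem}\label{tangent}
The following hold almost everywhere.
\begin{itemize}
\item[(i)] $V_j(X|\cC,\Theta)\subset V_j(X|\cC)$ for any random variable $\Theta$, which may depend on $j$. If $\Theta$ does not depend on $j$ and $\II([X];\Theta|\cC)=o(L)$, then $\mu_j(X|\cC,\Theta)=\mu_j(X|\cC)$.
\item[(ii)] $\Gamma_j$ is a subspace. It contains every translation that maps $\mu_j$ to a multiple of itself.
\item[(iii)] Suppose that almost surely $-\log\PP([X]_j|\cC)=\lambda j+o(L)$ for all $j\le L$. Then $\avg_J\dim\Gamma_j\le\lambda\le\avg_J\dim V_j$ for every long interval $J$. If, given $\cC$, the values of $X$ lie in an affine copy of $E$, then $\lambda\le\alpha\avg_J\dim V_j$.
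\end{itemize}
\end{lem}

\begin{proof}
(i) Use a randomly translated dyadic grid. Then $[X]_{j-m}$ contains $B(X,R2^{-j})$ with probability $1-O(R2^{-m})$. Resample $X'$ conditionally on $(\cC,\Theta,[X]_{j-m})$. The pair $(X',\cC)$ has the law of $(X,\cC)$, so the tangent measure at $X'$ has $0$ in its support. This says that $\lim2^j(X'-X)$ lies in the support of $\mu_j(X|\cC)$. Letting $m\to\infty$ gives the inclusion. For the second statement, the chain rule gives
\[
\sum_j\II\big([X]_{j+m};\Theta\,\big|\,[X]_{j-m},\cC\big)=o(L)
\]
for fixed $m$. Apply Pinsker's inequality and let $m\to\infty$.

(ii) The translations that map $\mu_j$ to a multiple of itself form a closed group $G_j$, and $G_{j+1}=2G_j$. Let $\delta_j\in(0,\infty]$ be the distance from $0$ to the other connected components of $G_j$. Then $\delta_{j+1}=2\delta_j$ has the same law as $\delta_j$. So $\delta_j=\infty$ and $G_j$ is a subspace. The logarithm of the multiple is a linear form on $G_j$, whose norm is halved when $j$ increases by one. For the same reason it vanishes.

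(iii) Fix $m$. By invariance, the ratio of the masses of $B(X,2^{-j})$ and $B(X,2^{-j-m})$ is at least $c2^{m\dim\Gamma_j}$ for a.e.\ $j$. Multiply these ratios, compare balls with cubes by \eqref{doubling}, and let $m\to\infty$. This gives the first inequality.

For the others we use local entropy averages, as in \cite{HS}. Consider the entropy of the law of $[X]_{j+m}$ given the observed $([X]_j,\cC)$. It differs from $-\log\PP([X]_{j+m}|[X]_j,\cC)$ by a martingale difference along $j\in m\Z$, with bounded variance. So its average over $J$ is $m\lambda$ almost surely. This entropy is at most $m\dim V_j+O(1)$. In the last case it is also at most $\alpha'm+O_{\alpha'}(1)$ for every $\alpha'>\alpha$. Let $m\to\infty$.
\end{proof}

In the next lemma $AB$ denotes a fixed bilinear map.

\begin{lem}\label{comm}
Let $A,B,X$ be bounded random vectors such that
\[
\II\big([X];[B]\,\big|\,[A],\cC\big)=o(L),\qquad\II\big([A];([B],[X-AB])\,\big|\,\cC\big)=o(L).
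\]
Then, almost surely, for a.e.\ $(i,j)$ with $i+j\le L$,
\[
V_i(A|\cC)\,V_j(B|\cC)\subset\Gamma_{i+j}(X|\cC,[A]).
\]
\end{lem}

\begin{proof}
We suppress the conditioning on $\cC$. We may round $A$, $B$ and $G=X-AB$ to multiples of $2^{-L}$ and redefine $X=G+AB$. This affects neither the hypotheses nor a.e.\ tangent measure. Use randomly translated grids and fix $m$.

Resample $A'$ conditionally on $(B,G,[A]_{i-m})$, and put $X'=G+A'B$. The triples $(A,B,X)$ and $(A',B,X')$ are exchangeable, and
\[
\II(A';(B,G)|A)\le\II(A;(B,G)|[A]_{i-m})=o(L).
\]
Together with the hypotheses and the chain rule, this gives
\[
\II\big([X];(A',B)\,\big|\,A\big)=o(L),\qquad\II\big(B;(A,A',[X])\big)=o(L).
\]
Given $(A,A',B)$, the vector $X'$ is a translate of $X$. So Lemma \ref{tangent} (i) yields
\begin{equation}\label{same}
\mu_{i+j}(X|A)=\mu_{i+j}(X|A,A',B)=\mu_{i+j}(X'|A').
\end{equation}

Now resample all variables conditionally on $(A,A',[X],[B]_{j-m})$, and mark the new ones by a tilde. The identity \eqref{same} also holds for the new sample. Its left side is unchanged, since $\tilde X=X+O(2^{-L})$. Hence the law of $X'$ given $A'$ has the same tangent measure at $X'$ as at
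\[
\tilde X'=X'+(A'-A)(\tilde B-B)+O(2^{-L}).
\]
By Lemma \ref{tangent} (ii), $\Gamma_{i+j}(X|A)$ contains $ee'$, where $e=\lim2^i(A'-A)$ and $e'=\lim2^j(\tilde B-B)$. By Lemma \ref{tangent} (i), given the original sample, $e$ and $e'$ are drawn successively from $\mu_i(A)$ and $\mu_j(B)$, restricted to cubes of side $2^m$. Let $m\to\infty$ and use that $\Gamma_{i+j}$ is a closed subspace.
\end{proof}

\subsection{A Kneser inequality for subspaces}
Let $\nu$ be a probability measure on the set of subspaces of $\R^n$. The function $\Psi(W)=\int\dim(V\cap W)\,d\nu(V)$ is upper semicontinuous and supermodular. Starting from $W_0=0$, choose $W_l\supsetneq W_{l-1}$ to maximize
\[
\big(\Psi(W_l)-\Psi(W_{l-1})\big)/\dim(W_l/W_{l-1}).
\]
List each maximum $\dim(W_l/W_{l-1})$ times. This gives the \emph{flag} of $\nu$ and its \emph{slopes} $1\ge\sigma_1\ge\dots\ge\sigma_n\ge0$. It is the usual Harder--Narasimhan construction: $\sigma_1+\dots+\sigma_m$ is the least concave majorant of $\max_{\dim W=m}\Psi(W)$. In particular, the slopes are Borel functions of $\nu$.

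\begin{lem}\label{kneser}
Let $V(i)$ and $G(i)$, $0\le i\le L$, be measurable families of subspaces. Let $S\subset[0,L]$ be measurable, with $S+1=S$ up to a null set. Suppose that on every long interval $V$ has distribution $\nu$ and $S$ has density at least $\varrho$. Suppose also that $V(i)\subset G(i+j)$ for a.e.\ $(i,j)$ with $j\in S$ and $i+j\le L$. Then, for every $W$ in the flag of $\nu$,
\[
\avg_{[0,L]}\dim(G\cap W)\ge\sum_{i\le\dim W}\Phi_\varrho(\sigma_i).
\]
\end{lem}

\begin{proof}
Replace $V$ and $G$ by the images of $V\cap W_l$ and $G\cap W_l$ in $W_l/W_{l-1}\simeq\R^m$, and sum over $l$ afterwards. Thus we may assume that
\[
\Psi(\R^m)=m\sigma,\qquad\Psi(W)\le\sigma\dim W\ \text{ for all }W,
\]
with $\sigma,\varrho>0$. We must show that $\avg\dim G\ge m\min\{1,\sigma+\varrho\}$.

Fix $\epsilon>0$. Consider measurable sets $T\subset[0,\epsilon L]$ with $T+1=T$ a.e., and let $|T|$ be the density of $T$ in this interval. Let $G_T(i)$ be the smallest subspace containing $V(i-j)$ for a.e.\ $j\in T$, and put
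\[
\Lambda(T)=\avg_{[\epsilon L,L]}\dim G_T,\qquad\lambda(x)=\inf\{\Lambda(T):|T|\ge x\}.
\]
The function $\Lambda$ is submodular and invariant under shifts of size $o(L)$. Clearly $\lambda(x)\ge m\sigma$ for $x>0$.

Suppose that $T$ has density $x>1-\sigma$ on some long interval, and let $W=G_T(i)$. Averaging $\dim(V(i-j)\cap W)$ over that interval gives
\[
m\sigma-(1-x)\operatorname{codim}W\le\Psi(W)\le m\sigma-\sigma\operatorname{codim}W .
\]
So $W=\R^m$ and $\Lambda(T)=m$. In particular $\lambda(x)=m$ for $x>1-\sigma$.

If there is no such interval, the average of $|T\setminus(T+\tau)|$ over $0\le\tau\le\eta L$ is at least $\sigma|T|$ for every $\eta>0$. By the diagonal principle, $|T\setminus(T+\tau)|\ge\sigma|T|$ for some $\tau=o(L)$. For a lifting of $T$, this quantity changes by $o(1)$ when $\tau$ increases by one. So it takes every value $y\in[0,\sigma|T|]$ at some $\tau=o(L)$. Submodularity for $T$ and $T+\tau$ gives
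\[
\lambda(x+y)+\lambda(x-y)\le2\Lambda(T)\qquad\text{if }x\le|T|,\ \ y<\sigma x,\ \ x+y\le1 .
\]
This also holds trivially when $\Lambda(T)=m$. Thus $\lambda$ is bounded and locally midpoint concave, hence concave on $(0,1)$. It follows that $\lambda(\varrho)\ge m\min\{1,\sigma+\varrho\}$. Finally, $G\supset G_T$ a.e.\ for $T=S\cap[0,\epsilon L]$, and we let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{geo}}\label{sec:pgeo}
For $\eta>0$ put $L=\eta N$. For a point $(a,b)\in N^{-1}\Z^2$ put $c=a+b$, $k=b-a$, and
\[
\cC=[a,b,c,k],\qquad\cC^+=[a,b,c,k+\eta].
\]
We choose $(a,b)$ uniformly, either in $\Delta\cap\{a+b<\varsigma\}$ or on the line $a+b=\varsigma-3\eta$. Functions on $\Delta$ are evaluated at its limit. Let $\eta\to0$ slowly. By uniformity and the diagonal principle, at a.e.\ such point the expansions of Lemma \ref{diff} (i) or (ii), respectively, hold with error $o(L)$. They hold for $\HH([P])$, and almost surely for $-\log\PP([P])$.

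First fix such a sequence $\eta_0$. Tile $[0,\varsigma N/2]$ by intervals $[aN,(a+\eta_0)N)$, placed so that a.e.\ $a$ is typical for the line $a+b=\varsigma-3\eta_0$. For $i$ in such an interval, let
\[
V(i)=V_i(\omega|\cC),
\]
with $\cC$ taken on that line. For each sample, disintegrate the law of $(\lim i/N,V(i))$ over its first coordinate. This gives measures $\nu_a$, and we let $\sigma_i(a)$ be their slopes. Lemma \ref{tangent} (iii) shows that $\sum_i\sigma_i=\int\dim V\,d\nu_a\ge u(a,\varsigma-a)$.

Next choose $\eta\to0$ with $\eta_0=o(\eta)$ and $\log N=o(L)$. By Lebesgue differentiation and the diagonal principle, we can arrange the following. Almost surely, for a.e.\ $a$, the family $V$ has distribution $\nu_a$ on every long subinterval of $[aN,aN+3L]$. From now on $\cC$ and $\cC^+$ refer to this $\eta$.

For a.e.\ $i\le L$, the cell that defines $V(aN+i)$ determines $\cC$. Adjoining $\cC$ to it adds $O(1)$ information. Both parts of Lemma \ref{tangent} (i) then give
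\begin{equation}\label{incl}
V(aN+i)\subset V_{aN+i}(\omega|\cC).
\end{equation}
At points with $\lim(a+b)<\varsigma$, the same holds with $\cC^+$ in place of $\cC$.

\emph{Time and direction.} We condition on $\cC$ and apply Lemma \ref{comm} to
\[
A=2^{kN}(t-t_k),\qquad B=2^{aN}\big(\nabla\phi(\omega_a)-\nabla\phi(\omega)\big),\qquad X=2^{bN}\big(Y^a-(Y^a)_b\big).
\]
By \eqref{gauge}, $(\cC,[B],[X-AB])$ and $[a+\eta,b+\eta,c,k]$ determine each other. So the two mutual informations in the lemma are, up to $O(1)$, differences of two increments of $\HH([P])$ in $a$, and of two increments in $k$. They are $o(L)$ for both choices of $(a,b)$.

Let $Q=\lim\nabla^2\phi(\omega)$ and $\Gamma(j)=\Gamma_j(X|\cC^+)$. By Lemma \ref{tangent} (iii), the set $S=\{j:V_j(A|\cC)\ne0\}$ has density at least $\beta/\alpha$ on long intervals. By \eqref{incl} and Lemma \ref{comm}, $QV(aN+i)\subset\Gamma(i+j)$ for a.e.\ $(i,j)$ with $j\in S$. Lemma \ref{kneser} now gives, for $W$ in the flag of $\nu_a$ and $0<\theta\le1$,
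\begin{equation}\label{sat}
\avg_{[0,\theta L]}\dim\big(W\cap Q^{-1}\Gamma\big)\ge\sum_{i\le\dim W}\Phi_{\beta/\alpha}(\sigma_i).
\end{equation}
We shall use this on the line $a+b=1-3\eta$ in Section \ref{sec:wave}. For the rest of this proof, $\lim(a+b)<\varsigma$. Taking $W=\R^n$ and using Lemma \ref{tangent} (iii), we get (i).

\emph{Direction and position.} We now condition on $\cC^+$ and apply Lemma \ref{comm}, with the inner product, to
\[
A^*=2^{aN}(\omega-\omega_a),\qquad B^*=X,\qquad X^*=2^{cN}\big(Z^a-(Z^a)_c\big)+A^*\cdot B^* .
\]
By \eqref{gauge}, $(\cC^+,[A^*],[X^*])$ and $[a+\eta,b,c+\eta,k+\eta]$ determine each other. The hypotheses hold because $H$ is differentiable. So $\Gamma_m(X^*|\cC^+,[A^*])=\R$ for a.e.\ $m$ such that $V(aN+i)\not\perp V_{m-i}(X|\cC^+)$ for a set of $i\le m$ of positive measure.

Suppose that $\sigma_1>\frac12$ and $\beta>0$. By \eqref{sat}, both $W_1\cap V(aN+i)$ and $W_1\cap Q^{-1}\Gamma(m-i)$ have average dimension greater than $\frac12\dim W_1$ over $i\le m$. So they share a vector $e\ne0$ for a set of $i$ of positive measure. Since $e\cdot Qe>0$, the condition above holds for a.e.\ $m$. Lemma \ref{tangent} (iii) gives $w=1$, which is (ii).

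If $n=1$, the set $\{j:V_j(X|\cC^+)\ne0\}$ has density at least $v$ on long intervals. Lemma \ref{kneser} with this set, and Lemma \ref{tangent} (iii), give (iii).\qed

\section{From waves to configurations}\label{sec:wave}

We now prove Proposition \ref{wave}. Fix a large integer $M$, and put $K=2^M$ and $\ell_*=\lfloor N/2M\rfloor$. Constants do not depend on $M$, but terms $o(N)$ may. Choose a sequence of $N$, sets $E_N$, and Schwartz functions with $\|f\|_p=1$, for which the left side of \eqref{local} is $2^{\mathbf sN+o(N)}$. Write $g(t,x)=e^{it\psi(D)}P_Nf(x)$.

\subsection{An uncertainty principle at one scale}
A \emph{cap} of level $\ell$ is a dyadic cube $\tau\subset[0,1)^n$ of side $K^{-\ell}$, with lower corner $\omega_\tau$. Decompose $g$ by a smooth partition of unity in $\omega$ adapted to the caps of level $\ell_*$. Let $g_\tau$ be the sum of the pieces belonging to subcaps of $\tau$. In the coordinates
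\[
t^\tau=2^NK^{-2\ell}t,\qquad y^\tau=2^NK^{-\ell}\big(y+t\nabla\phi(\omega_\tau)\big),\qquad z^\tau=2^N\big(z+y\cdot\omega_\tau+t\phi(\omega_\tau)\big),
\]
the spectrum of $g_\tau$ lies in a fixed compact set, on which the last frequency is $\sim1$. If $\theta$ is a child of $\tau$ and $e_\theta=K^\ell(\omega_\theta-\omega_\tau)$, then
\begin{equation}\label{child}
t^\theta=K^{-2}t^\tau,\qquad y^\theta=K^{-1}\big(y^\tau+O(1)t^\tau\big),\qquad z^\theta=z^\tau+e_\theta\cdot y^\tau+O(1)t^\tau .
\end{equation}

A \emph{packet} $T$ of level $\ell\ge1$ is a cap $\theta$ of that level, together with a point of a fixed fine lattice in the coordinates of $\theta$. Let $g(T)$ be the value of $g_\theta$ at that point. The sampling theorem gives $g_\theta=\sum_Tg(T)\chi_T$. In these coordinates the $\chi_T$ are translates of one function $\chi$, whose spectrum is again compact with last frequency $\sim1$. Taking $\widehat\chi$ in a Gevrey class, we have $|\chi(X)|\lesssim e^{-|X|^{1/2}}$.

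The packets of level $0$ are the points $(t,x)$ with $t\in E_N$ and $x\in(x_t+2^{-N}\Z^d)\cap[0,1)^d$. We choose the $x_t$ so that $2^{-dN}\sum_T|g(T)|^p$ is at least the left side of \eqref{local}.

A \emph{block} $\cB$ is the set of packets with a given cap $\tau$ and a given time, whose coordinates $(y^\tau,z^\tau)$ lie in a given cube of the grid of side $K$. Measure the distance from the centre of $\cB$ to a packet with child cap $\theta$ by $1+|t^\theta|+|y^\theta|+|z^\theta|/K$. For dyadic $R\ge1$, let $\mathcal P=\mathcal P(\cB,R)$ be the set of these packets at a distance in $[R,2R)$. Then $\#\mathcal P\le(KR)^C$. Put
\[
g^R=\sum_{T'\in\mathcal P}g(T')\chi_{T'},\qquad\cM=\sum_{T'\in\mathcal P}|g(T')|^2 .
\]
Call $T'\in\mathcal P$ \emph{heavy} if $|g(T')|^2\ge\cM/(K^n\#\mathcal P)$. For a subspace $\Gamma\subset\R^n$, let $\fn(\Gamma)$ be the largest number of caps $\theta$ of heavy packets such that $e_\theta$ lies within $1/K$ of one translate of $\Gamma^\perp$. A \emph{slab} is the set of $T\in\cB$ for which the projection of $y^\tau$ to $\Gamma^\perp$ lies in a given unit cube.

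\begin{lem}\label{fup}
For every slab $\Sigma$,
\[
\sum_{T\in\Sigma}|g^R(T)|^2\lesssim e^{-c\sqrt R}K^{\dim\Gamma}\,\fn(\Gamma)\,\cM .
\]
\end{lem}

\begin{proof}
Work at the time of $\cB$, in the variables $(y^\tau,z^\tau)$ with dual variables $(\xi,\zeta)$. The slab lies in a box with sides $O(K)$ along $\Gamma\times\R$ and $O(1)$ along $\Gamma^\perp$. Take a function $F$ with $|F|\ge1$ on this box, with spectrum in the dual box, and of size $O(e^{-\sqrt r})$ outside the $r$-fold dilate of the box.

Let $G_\theta$ be any part of the sum $g^R$ with a single cap $\theta$. By \eqref{child}, the spectrum of $FG_\theta$ is bounded. On it, $\zeta\sim1$ and $\xi/\zeta$ is within $O(1/K)$ of $e_\theta+\Gamma^\perp$. Integrating first in $z^\tau$, we find $\int|F|^2|\chi_{T'}|\lesssim e^{-c\sqrt R}K^{\dim\Gamma}$. By the Cauchy--Schwarz inequality,
\[
\|FG_\theta\|_2^2\lesssim e^{-c\sqrt R}K^{\dim\Gamma}\sum|g(T')|^2,
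\]
where the sum is over the packets in $G_\theta$. The points of $\Sigma$ are separated, so the sum over $\Sigma$ is $\lesssim\|Fg^R\|_2^2$. For the heavy packets the spectra overlap $O(\fn(\Gamma))$ times. For the others they overlap at most $K^n$ times, and these packets contribute at most $K^{-n}\cM$ to $\cM$. Plancherel's theorem finishes the proof.
\end{proof}

\subsection{A random chain of packets}
By pigeonholing, there is a set of packets of level $0$ on which $|g|$ is constant up to a factor $2$ and at least $2^{-CN}$, and which carries a fraction $\gtrsim1/N$ of $\sum|g(T)|^p$. Choose $T_0=(t,x)$ uniformly in it.

Given $T_\ell$, with block $\cB_\ell$, let $R_\ell$ be the least $R$ with $|g(T_\ell)|\le2R|g^R(T_\ell)|$. It exists because $g_\tau=\sum_Rg^R$. Choose a heavy packet $T_{\ell+1}\in\mathcal P(\cB_\ell,R_\ell)$ with probability proportional to $|g(T_{\ell+1})|^2$. Let $\omega$ be the corner of the cap of $T_{\ell_*}$. This defines a configuration.

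By Lemma \ref{fup}, $|g(T_\ell)|^2\le(KR_\ell)^Ce^{-c\sqrt{R_\ell}}|g(T_{\ell+1})|^2$. As $|g(T_{\ell_*})|\le2^{CN}$, every chain has $\sum_\ell\sqrt{R_\ell}\lesssim N$. Let $D_\ell$ be $1$ plus the distance from $T_\ell$ to $T_0$ in the coordinates $(t^\tau,y^\tau)$ of the cap of $T_\ell$. By \eqref{child}, $D_{\ell+1}\le D_\ell/4+CR_\ell$, so $\sum_\ell\sqrt{D_\ell}\lesssim N$. Consequently $T_\ell$ and $T_0$ differ by at most $N^C$ in all three coordinates. By concavity,
\begin{equation}\label{err}
\sum_\ell e_\ell\lesssim\frac{\log M}MN,\qquad\text{where }e_\ell=\E\log(2R_\ell D_\ell).
\end{equation}

To make the configuration uniform, take $m\to\infty$ with $m^5=o(N)$. Sort the chains by the numbers $-N^{-1}\log\PP([P])$, rounded to multiples of $1/m$, for admissible $P\in m^{-1}\Z^4$. These numbers are bounded with probability $1-o(1)$, so some class has probability $2^{-o(N)}$. We condition on this class. With probability $1-o(1)$, this changes each of the numbers by $o(1)$. Cells with parameters within $O(1/m)$ determine each other up to $2^{O(N/m)}$ possibilities. So a subsequence is a uniform configuration.

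All probabilities now refer to the conditioned law. The bound \eqref{err} remains true, since it was proved for each chain. Let $\delta_\ell$ be the expected relative entropy of the new law of $T_{\ell+1}$, given $T_0,\dots,T_\ell$, with respect to the old one. By the chain rule, $\sum_\ell\delta_\ell=o(N)$. Define
\[
\cE_\ell(k)=\E\log|g(T_\ell)|^2+\HH(T_\ell,t_k)+n\ell M-dN .
\]

\subsection{The two ends of the chain}
Conditioning lowers $\HH(T_0)$ by $o(N)$, and $\HH(T_0)-dN=Nh(0,1)+o(N)$. By the choice of $T_0$,
\begin{equation}\label{end0}
\mathbf sN\le(1+\kappa)\cE_0(1)-\kappa Nh(0,1)+o(N).
\end{equation}

Fix $a\in[0,\frac12]$ and put $\upsilon_a=2^{-(n+2)aN}$. Consider the packets $T$ of level $\ell_*$ with time at most $N^C$ in absolute value. Each $g(T)$ is the inner product of $f$ with a wave packet. By integration by parts, this wave packet decays rapidly off an $N^C$-dilate of the plank $|y^\theta-y^\theta(T)|,|z^\theta-z^\theta(T)|\le1$ at time zero.

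Group the packets by the value $\mathcal Q$ of the cell $[a,a,2a,0]$, computed from their own time, position and cap. By \eqref{gauge}, the dilated planks of a group lie in a box of volume $N^C\upsilon_a$. We claim that
\[
\sum_{\mathcal Q}\upsilon_a\Big(\frac{\upsilon_{1/2}}{\upsilon_a}\sum_{T\in\mathcal Q}|g(T)|^2\Big)^{p/2}\le2^{o(N)}\|f\|_p^p .
\]
For $p=2$ this is Bessel's inequality. The $p=\infty$ version follows from Bessel's inequality applied to the restriction of $f$ to a $2^{o(N)}$-dilate of the box. Interpolation gives the claim.

The group of $T_{\ell_*}$ and the cell $[a,a,2a,0]$ determine each other up to $N^C$ possibilities. Gibbs' inequality, applied to both sums, gives
\begin{equation}\label{end1}
(1+\kappa)\cE_{\ell_*}(0)-\kappa Nh(a,a)\le o(N).
\end{equation}
By \eqref{end0} and \eqref{end1}, Proposition \ref{wave} follows for large $M$ once we show
\begin{equation}\label{mass}
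\cE_0(1)-\cE_{\ell_*}(0)\le N\Big(\fm(1)+C\frac{\log M}M\Big)+o(N).
\end{equation}

\subsection{Proof of \eqref{mass}}
We use the objects of Section \ref{sec:pgeo} with $\varsigma=1$, taking $L\in M\Z$. Choose points $(a,b)$ on the line $a+b=1-3\eta$ such that the \emph{windows} $[bN,bN+L)$ tile $[N/2,N]$, up to a set of length $O(L)$. We place them so that $N-bN\in M\Z$ and a.e.\ point is typical. Step $\ell$ belongs to the window containing $j=N-(\ell+1)M$. Then $\ell M\in[aN+2L,aN+3L)$. Put $k^+=k+\eta$.

\emph{One step.} Let $q\supset q'$ be the dyadic cubes of sides $2^{-j}$ and $2^{-j-M}$ containing $Y^a$, and let
\[
\cG=(\cB_\ell,R_\ell,\cC^+,q).
\]
This is a function of $T_0,\dots,T_\ell$. Let $\Gamma$ be a subspace depending only on $(\cC^+,q)$, and let $\Sigma$ be the slab containing $T_\ell$. By Gibbs' inequality and Lemma \ref{fup},
\[
\E\log|g(T_\ell)|^2+\HH(T_\ell|\cG,\Sigma)\le\E\big[M\dim\Gamma+\log\fn(\Gamma)+\log\cM\big]+O(1).
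\]
The heavy packets carry at least half of $\cM$, so the choice of $T_{\ell+1}$ gives
\[
\E\log\cM\le\E\log|g(T_{\ell+1})|^2+\HH(T_{\ell+1}|\cG)+\delta_\ell+1 .
\]

We also have $\HH(\cG|T_{\ell+1},t_{k^+})\lesssim e_\ell$. Indeed, specifying $R_\ell$ and the dyadic size of $D_\ell$ costs $O(e_\ell)$. The time $t_{k^+}$ is finer than the time lattice of level $\ell$. So $(T_{\ell+1},t_{k^+})$ leaves $(2R_\ell D_\ell)^C$ choices for $\cB_\ell$. It leaves as many for $(\cC^+,q)$, by \eqref{gauge}, since $bN\le j\le(a+k^+)N$ and $N^C\le2^{L}$. Adding $\HH(\cG)$ to the two inequalities, we obtain
\begin{equation}\label{step}
\cE_\ell(k^+)-\cE_{\ell+1}(k^+)\le\HH(\Sigma|\cG)+\E\big[M\dim\Gamma+\log\fn(\Gamma)\big]-nM+\delta_\ell+Ce_\ell .
\end{equation}
For $\Gamma=\R^n$ the right side is at most $\delta_\ell+Ce_\ell$. Our second choice of $\Gamma$ is a lifting of the subspace $\Gamma(j-bN)$ in \eqref{sat}. That subspace depends only on $(\cC^+,q)$, because tangent measures at points of $q$ are translates of one another. We estimate the terms of \eqref{step} for this choice. Null sets are harmless, since each step contributes $O(M)$ to these terms.

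\emph{The slab.} Let $\lambda$ be the law of $Y^a$ given $\cC^+$. Let $\Sigma'$ be the cube of side $2^{-j-M}$ in $\Gamma^\perp$ containing the projection of $Y^a$. Since $j+M\le(a+k^+)N$, \eqref{gauge} gives $\HH(\Sigma|\cG,\Sigma')\lesssim e_\ell$. Give $\Sigma'$ the weight
\[
\lambda\{y\in3q:y\text{ projects into }C\Sigma'\}\big/\lambda(3q).
\]
These weights have sum $O(1)$. By $\Gamma$-invariance, the observed weight is a.e.\ at least $cK^{\dim\Gamma}\lambda(q')/\lambda(3q)$. Also $\E\log(\lambda(3q)/\lambda(q))=O(1)$. By Gibbs' inequality, for a.e.\ step,
\begin{equation}\label{slab}
\HH(\Sigma|\cG)+M\,\E\dim\Gamma\le\HH(q'|q,\cC^+)+Ce_\ell .
\end{equation}

\emph{The heavy caps.} For a.e.\ chain and step, $R_\ell$ stays bounded, and the relative entropy defining $\delta_\ell$ tends to zero. Then every heavy packet has conditional probability bounded below, given $T_0,\dots,T_\ell$. The cell defining $V=V(\ell M)$ is a function of these variables. By Lemma \ref{tangent} (i), all $e_\theta$ of heavy packets lie within $O(1/K)$ of one translate of $V$.

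If $e\in V\cap Q^{-1}\Gamma$, then $Qe\in\Gamma$ and $e\cdot Qe\gtrsim|e|^2$. So the projection to $\Gamma$ is bounded below on $V\cap Q^{-1}\Gamma$. Therefore, for any subspace $W$,
\begin{align*}
M^{-1}\big(\log\fn(\Gamma)-C\big)&\le\dim V-\dim(V\cap Q^{-1}\Gamma)\\
&\le\big(\dim V-\dim(V\cap W)\big)+\big(\dim W-\dim(W\cap Q^{-1}\Gamma)\big).
\end{align*}
Take for $W$ the member of the flag of $\nu_a$ formed by the slopes with $\sigma_i\ge1-\Phi_{\beta/\alpha}(\sigma_i)$. Over the steps of the window, the first bracket has average $\sum_{i>\dim W}\sigma_i$. The second is controlled by \eqref{sat}. Restricting to multiples of $M$ does not change these averages, since $V$ and $\Gamma$ are a.e.\ invariant under unit shifts of the scale. Hence $\E\log\fn(\Gamma)$ has average at most $M\fd+C$ over a.e.\ window.

\emph{Summation.} Let $J\subset[0,1]$ be a finite union of intervals. We use the second choice of $\Gamma$ in the windows with $k\in J$, and $\Gamma=\R^n$ in the others. Apart from the errors $\delta_\ell+Ce_\ell$, the latter contribute nothing. By \eqref{step} and \eqref{slab}, a typical window with $k\in J$ contributes at most
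\[
\HH([a,b+\eta,c,k^+])-\HH(\cC^+)+L(\fd-n)+o(L).
\]
In the next window, $\cC^+$ is replaced by $[a-\eta,b+\eta,c,k^++2\eta]$. By Lemma \ref{diff} (ii), the entropy difference above equals the increment of $\HH(\cC^+)$ between the two windows, plus $L(u-2\beta)+o(L)$. These increments telescope. Each window has length $2\eta$ in depth, so the definition of $v_\partial$ shows that the total is at most
\[
\frac N2\int_J(v_\partial+\fd-n)\,dk+o(N).
\]

Between consecutive windows we must replace $k^+$ by $k^++2\eta$. As $(T_\ell,t_{k^+})$ leaves $N^C$ choices for $\cC^+$, this raises $\cE_\ell$ by at most
\[
\HH(t_{k^++2\eta}|\cC^+)+O(\log N)=2L\beta+o(L).
\]
These terms add up to $N\int_0^1\beta_\partial+o(N)$. The atypical windows and the ends of $[N/2,N]$ contain $o(N/M)$ steps. Each such step costs $O(M+e_\ell)$, and the changes of $k$ there cost $o(N)$ in total. Finally, use \eqref{err} and let $J$ approximate the set where $v_\partial+\fd<n$. This proves \eqref{mass}, and with it Proposition \ref{wave}.\qed

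\section{Sharpness of the regularity exponent}\label{sec:sharp}

We know that $s\ge s_p$ is necessary, and $p_*\le4$ when $\alpha\le1$. So the following proposition completes the proof of Theorem \ref{main}. It needs no condition on $\rho=\gamma/\alpha$.

\begin{prop}
Let $0<\gamma\le\alpha\le1$ and $\psi(\xi)=|\xi'|^2/\xi_d$, and let $\varphi=1$ near $2\pi e_d$. There is a set $E\subset[1,2]$ with $\dim_{qA}E\le\gamma$ and $\dim_AE\le\alpha$ such that, for $2\le p\le4$, the estimate \eqref{ls} implies
\[
s\ge\frac\gamma p+\frac{1-\rho}2s_p .
\]
\end{prop}

\begin{proof}
Let $L$ run over the large powers of $4$. Put $N=L^2$, and let $l$ be the largest even integer not exceeding $\rho L$. Let $\mathcal D$ be the set of integers
\[
m=\mu L+m',\qquad\sqrt L\le\mu<L,\quad1\le m'\le l,\quad\lfloor\alpha m\rfloor>\lfloor\alpha(m-1)\rfloor .
\]
Let $F_L$ consist of the sums $\sum_{m\in\mathcal D}\epsilon_m2^{-m}$ with $\epsilon_m\in\{0,1\}$. This set is $2^{-N}$-separated and has $2^{\gamma N+o(N)}$ elements. With $b=\max\{0,\lfloor\frac{L-l}2-2\log L\rfloor\}$, put
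\[
\Lambda=\Big\{2^{l/2}\sum_{\mu=0}^{L-2}\xi_\mu2^{\mu L}:\ \xi_\mu\in\Z\cap[0,2^b)\Big\},\qquad g_t(y)=\sum_{\xi\in\Lambda}e^{2\pi i(y\xi+2^{-N}t\xi^2)} .
\]
Then $\Lambda\subset[0,2^{N-L}]$ and $\#\Lambda=2^{(1-\rho)N/2+o(N)}$. Norms of $g_t$ are taken over $[0,1]$.

\emph{Concentration on $F_L$.} Each $t\in F_L$ has the form $\sum_\mu t_\mu2^{-l-\mu L}$ with integers $0\le t_\mu<2^l$. So, for $\xi\in\Lambda$,
\[
2^{-N}t\xi^2=\sum_{\mu,\mu',\mu''}t_\mu\xi_{\mu'}\xi_{\mu''}2^{(\mu'+\mu''-\mu-L)L}.
\]
Every term is an integer or is at most $2^{l+2b-L}\le L^{-4}$. Thus the sum is within $1/L$ of an integer. It follows that $|g_t(y)|\gtrsim\#\Lambda$ whenever all the numbers $2^{l/2+\mu L}y$, $\mu\le L-2$, are within $2^{-b}/(100L)$ of integers. By pigeonholing, these $y$ have measure at least $(100L2^b)^{1-L}$. Hence
\begin{equation}\label{conc}
\|g_t\|_p^p\ge2^{-o(N)}(\#\Lambda)^{p-1},\qquad t\in F_L .
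\end{equation}

\emph{A flat initial time.} Majorize $\mathbf 1_{[-2,2]}$ by a nonnegative function with spectrum in $[-1,1]$. This gives
\[
\int_{-2}^2\|g_t\|_4^4\,dt\lesssim\#\big\{(\xi,\xi',\xi'')\in\Lambda^3:|\xi-\xi'||\xi-\xi''|\le2^N\big\}.
\]
An interval of length $R\in[1,2^N]$ contains at most $2^{o(N)}R^{(1-\rho)/2}$ points of $\Lambda$. By dyadic summation the count is at most $2^{o(N)}(\#\Lambda)^2$. Since $L=o(N)$, there is $t_L\in[1+2^{-L},1+2^{1-L}]$ with
\begin{equation}\label{flat}
\|g_{-t_L}\|_4\le2^{o(N)}(\#\Lambda)^{1/2}.
\end{equation}

\emph{The set.} Let $E=\bigcup_L(t_L+F_L)$. For an interval $I$ and $\delta\le|I|$, let $J=[\log\frac1{|I|},\log\frac1\delta]$. The part of $t_L+F_L$ in $I$ is covered by $O(2^{\#(\mathcal D\cap J)})$ intervals of length $\delta$, and
\[
\#(\mathcal D\cap J)\le\min\{\alpha|J|+O(1),\ \gamma|J|+O(L)\}.
\]
Moreover, $\mathcal D\cap J$ is empty unless $L\le(\log\frac1\delta)^{2/3}$. The pieces with $2^{-L}<\delta$ lie within $O(\delta)$ of $1$, and only $O(1+|J|)$ of the other pieces meet $I$. Therefore $\dim_AE\le\alpha$ and $\dim_{qA}E\le\gamma$.

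Finally, \eqref{ls} implies the same estimate for trigonometric polynomials on $\R^d/\Z^d$, as one sees by multiplying them with a slowly varying cutoff. Apply it with $j=N$, with $E_N=t_L+F_L$, and with
\[
f(y,z)=e^{2\pi i2^Nz}\prod_{i=1}^ng_{-t_L}(y_i).
\]
At time $t_L+t$ the solution has modulus $\prod_i|g_t(y_i)|$. By \eqref{conc} and \eqref{flat},
\[
2^{psN}\ge2^{\gamma N-o(N)}(\#\Lambda)^{n(p/2-1)} .
\]
Letting $L\to\infty$ gives $ps\ge\gamma+\frac{1-\rho}2ps_p$.
\end{proof}

\end{document}
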